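\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{Subfields, higher dimensions, and an incidence conjecture of Bourgain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note has two purposes. The first is to show that finite subfields are the only obstruction to Bourgain's conjecture on points and lines in $3$-space, and thereby to answer a question of Ellenberg and Hablicsek. The second is to prove a form of the conjecture in every dimension, in the optimal range of characteristics.

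Bourgain conjectured that if $N^2$ lines in $3$-space have only $O(N)$ members in any plane, then a set with $N$ points on each of them has size at least a constant times $N^3$. Guth and Katz \cite{GK} proved this in characteristic $0$. Ellenberg and Hablicsek \cite{EH} proved it over any field, under the further hypothesis that no flexy surface of degree $e$ contains more than $2Ne$ of the lines. Here a surface is {\em flexy} if, at every smooth point, the quadratic term of its equation is divisible by the linear term. We determine what happens when that hypothesis is dropped. Throughout, a {\em variety} is an irreducible closed subvariety of affine space over the algebraic closure $\bar k$ of the ground field, and a {\em surface} is a variety of dimension $2$.

\begin{thm}\label{th:three}
Let $k$ be a field, let $L$ be a set of $N^2$ lines in $k^3$ with at most $2N$ in any one plane, and let $S$ be a set having at least $N$ points on every line of $L$. Put $c=10^{-7}$. If $|S|<cN^3$, then
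\begin{itemize}
\item $k$ has a finite subfield whose order $r$ satisfies $|S|\ge c\max(N^3/r,\ rN^2)$;
\item some flexy surface, of degree $e$ say, contains more than $2Ne$ lines of $L$.
\end{itemize}
\end{thm}

The second conclusion is the theorem of \cite{EH}; the first is the new one. Taking a geometric mean gives $|S|\ge cN^{5/2}$. Up to the constant this is the bound of Koll\'ar \cite{Ko}, which is to our knowledge the best previously available without a restriction on the characteristic or on flexy surfaces. Recently Lewko \cite{Le} and Miao and Xie \cite{MX} proved Szemer\'edi--Trotter theorems in characteristic $p$, which Yu \cite{Yu} made tight over algebraically closed fields. Pham, Shen, Tran and Xue \cite{PSTX} then obtained a Guth--Katz incidence bound for fewer than $p^2/6$ lines in $3$-space. These results depend on the field only through its characteristic, whereas Theorem~\ref{th:three} distinguishes, for instance, $\F_{2^{100}}$ from $\F_{2^{101}}$.

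Ellenberg and Hablicsek asked whether, for $q=p^m$ with $m>1$, the smallest union of $q^2$ lines in $\F_q^3$ with at most $q$ in a plane has order $q^{3-1/d}$, where $d$ is the least prime factor of $m$. The lower bound known was of order $q^{5/2}$ \cite{MT,Ko}, which settles the question only for even $m$. The answer is yes for every $m$, and we can even find the leading constant.

\begin{cor}\label{co:fq}
Let $q$ be a prime power which is not prime, and let $r$ be the order of the largest proper subfield of $\F_q$. Let $\mu(q)$ be the least size of the union of $q^2$ lines in $\F_q^3$ with at most $q$ in any plane. Then
\[
cq^3/r\le\mu(q)\le q^3/r
\qquad\text{and}\qquad
\mu(q)=\bigl(1+O(r^{-1/3})\bigr)\,q^3/r .
\]
\end{cor}

The lower bound $cq^3/r$ is Theorem~\ref{th:three} with $N=q$. (If the subfield provided by the theorem is $\F_q$ itself, use the bound $crN^2$.) The asymptotic formula will be read off from the proof of the theorem. The upper bound comes from the example in \cite{EH}, which we twist by a scalar so that it also covers quadratic extensions.

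Let $q=r^m$ with $m\ge2$, let $\Tr$ be the trace from $\F_q$ to $\F_r$, and fix $\theta\in\F_q\setminus\F_r$. The set
\[
S=\{(x,y,z)\in\F_q^3:\ \Tr(x+\theta(yz^r-y^rz))=0\}
\]
has $q^3/r$ points. It contains the $q^2$ distinct lines
\begin{equation}\label{eq:lines}
t\mapsto\bigl(a+(\theta b^r-(\theta b)^{1/r})t,\ b+vt,\ t\bigr),
\qquad \Tr a=0,\quad b\in\F_q,\quad v\in\F_r,
\end{equation}
because on such a line $yz^r-y^rz=bt^r-b^rt$, and $\Tr(\theta bt^r)=\Tr((\theta b)^{1/r}t)$. Writing out the trace and replacing the exponent $q$ by $1$, we see that $S$ is cut out by a polynomial $f$ of degree at most $r^{m-1}+r^{m-2}<q$. So $f$ vanishes identically on each of the lines. A plane contained in $S$ would be a graph over the $yz$-plane. This would force the $\F_r$-bilinear form $\Tr(\theta(yz^r-y^rz))$ to be affine, hence zero; but at $y=1$ it equals $\Tr((\theta^{1/r}-\theta)z)$. Thus $f$ vanishes on no plane, and each plane contains at most $\deg f<q$ of the lines.

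\begin{rem}
It follows that Bourgain's conjecture holds over a given field $k$, with a constant depending on $k$, if and only if the finite subfields of $k$ have bounded order. In particular it holds over every finitely generated field.
\end{rem}

In higher dimensions one must exclude more than linear subspaces, as Tao's example of a quadric in $\F_q^4$ shows \cite{Ta}. Our second theorem says that varieties of bounded degree suffice. It makes no assumption on the number or position of the lines.

\begin{thm}\label{th:all}
For every $n$ there is a constant $C=C(n)$ with the following property. Let $k$ be a field and $N$ a positive integer, with $N\le p$ if $k$ has characteristic $p>0$. Let $S\subset k^n$ be finite. Then there are varieties $Z_1,\dots,Z_s\subset\A^n$ of degree at most $C$ such that
\begin{itemize}
\item every line containing at least $N$ points of $S$ lies in some $Z_i$;
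\item $\sum_i N^{\dim Z_i}\le C|S|$.
\end{itemize}
\end{thm}

\begin{cor}\label{co:all}
Let $k$, $N$ and $C$ be as in Theorem~\ref{th:all}.
\begin{itemize}
\item Let $L$ be a set of lines in $k^n$ such that every variety $Z$ of degree at most $C$, including $\A^n$, contains at most $AN^{\dim Z-1}$ of them. Then a set with $N$ points on each line of $L$ has at least $N|L|/(AC)$ elements.
\item The union of any set of lines in $\F_p^n$ has size within a factor $C$ of the minimum of $\sum_i p^{\dim Z_i}$, taken over all coverings of the lines by varieties $Z_i$ of degree at most $C$.
\end{itemize}
\end{cor}

\begin{proof}
For the first statement, $|L|\le\sum_i AN^{\dim Z_i-1}\le AC|S|/N$. For the second, take $N=p$ and recall that $|Z(\F_p)|\le p^{\dim Z}\deg Z$.
\end{proof}

With $|L|=N^{n-1}$ and $A=O(1)$, the first statement is Bourgain's conjecture in dimension $n$. Lines of $\F_p^n$ with distinct directions satisfy its hypothesis with $N=p$ and $A=O_n(1)$, so it contains the prime-field case of Dvir's Kakeya theorem \cite{Dv}, apart from the constant. The closest earlier result we know is due to Walsh \cite{Wa}. His bounds hold over every field, but they require control of the number of lines in varieties of {\em unbounded} degree. Over $\R$, Sharir, Sheffer and Solomon \cite{SSS} work with bounded degree, at the cost of an $\varepsilon$ in the exponent. Their bounds, like those of \cite{PSTX}, are also sharp or nearly so for denser configurations, which we do not address.

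\begin{rem}\label{re:range}
The range $N\le p$ is optimal up to a constant factor, already for $n=3$. In the example above take $r=p$ and $m=2$, so that $f=x+x^p+(\theta-\theta^p)(yz^p-y^pz)$ defines a smooth projective surface of degree $p+1$. Fix $h$, let $p$ be large, and write $J(M)=\F_p+\theta\{0,\dots,M-1\}$. Keep the lines \eqref{eq:lines} with $b\in J(h^3)$ and $v\in\{0,\dots,h-1\}$, and on them the points with $t\in J(h^2)$. With $N=h^2p$, this gives $N^2$ lines with $N$ points each. All the points have $y\in J(2h^3)$, so there are at most $2p^3h^5=2N^3/h$ of them. But a surface of degree at most $C$ contains at most $C(p+1)\le 2CN$ of the lines, so every covering has $\sum N^{\dim Z_i}\ge N^3/(2C)$.
\end{rem}

One might hope to merge the two theorems, replacing the condition $N\le p$ by a loss that depends only on the subfields of $k$. This is impossible. In the next proposition one may take $q=p^m$ with $m$ prime, so that $\F_p$ is the only proper subfield.

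\begin{prop}\label{pr:five}
Fix a prime $p$ and a constant $C\ge1$. There is a $c'>0$ such that, for all large powers $q$ of $p$, there is a set $S\subset\F_q^5$ of $q^4$ points for which every covering of the lines in $S$ by varieties of degree at most $C$ has $\sum q^{\dim Z_i}\ge c'q^5$.
\end{prop}

\begin{proof}
Fix a power $Q>C$ of $p$, on which the implied constants may depend. Let $X$ be the hypersurface $z=x_1^{Q+1}+\dots+x_4^{Q+1}$, and let $S=X(\F_q)$. The line through $P=(a,z_0)\in S$ with direction $(u,w)$ lies in $X$ exactly when
\[
w=\sum a_i^Qu_i,\qquad \sum a_i^{1/Q}u_i=0,\qquad\sum u_i^{Q+1}=0 .
\]
If $z_0\ne0$, the plane in $\P^3$ given by the second equation is not tangent to the surface given by the third. The lines of $X$ through $P$ then form a cone over a smooth plane curve of degree $Q+1$. This cone spans a $3$-space $\Lambda_P\not\subset X$. By the Weil bound there are at least $q^5/4$ pairs $(P,\ell)$ with $z_0\neq0$ and $\ell$ an $\F_q$-line of $X$ through $P$. It is enough to show that a variety $Z$ of degree at most $C$ contains the line $\ell$ for only $O(q^{\dim Z})$ of these pairs.

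If $Z\not\subset X$, then $Z\cap S$ has $O(q^{\dim Z-1})$ points, each in $O(q)$ pairs. Suppose $Z\subset X$. Since $Z$ is cut out by polynomials of degree at most $C<Q+1$, it cannot contain the cone at $P$ without containing $\Lambda_P$. So it contains only $O(1)$ lines of each cone, and it has $O(q^{\dim Z})$ rational points.
\end{proof}

\begin{question}
Are subfields the only obstruction in dimension $4$? Our results leave this case open. We also do not determine the least size of $S$ in Theorem~\ref{th:three} for every pair $(k,N)$. For example, does the conjecture hold over $\F_p(t)$ with a constant independent of $p$?
\end{question}

\bigskip

We turn to the proofs, beginning with Theorem~\ref{th:three}. The point is that, outside a small curve, the lines through a point of a surface are few unless their directions lie on a projective line over a finite field. The normal form used below is the analogue for surfaces of one familiar for non-reflexive curves (see \cite{GV}). The count of zeros of the resulting binary form is well known (see \cite{Bl,Ch}).

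\begin{lem}\label{le:local}
Let $k$ be a field and $X\subset\A^3$ a surface of degree $e\ge2$. There are an integer $r$ with $1\le r\le e$ and a proper closed subset $\Gamma\subset X$ such that
\begin{itemize}
\item $\Gamma$ contains at most $4e^2$ lines, and meets every other line of $X$ in at most $4e$ points;
\item each point of $X\setminus\Gamma$ lies on at most $r+1$ lines of $X$ that are defined over $k$;
\item if $r>1$ then $k$ has a subfield of order $r$, and if $r>2$ then $X$ is flexy.
\end{itemize}
\end{lem}

\begin{proof}
Let $F$ be an irreducible equation for $X$. Since $\bar k$ is perfect, we may permute the coordinates so that $F_z\neq0$. Then $x,y$ are local coordinates on the nonempty smooth open set $U=X\setminus V(F_z)$, and they define derivations $\partial_x,\partial_y$ of $K=\bar k(X)$. Put
\[
\alpha_1=\partial_xz,\qquad\alpha_2=\partial_yz,\qquad\alpha_0=z-x\alpha_1-y\alpha_2 .
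\]
Each $\alpha_i$ has the form $G/F_z$ with $G$ a polynomial of degree at most $e$. They are not all constant, since $X$ is not a plane. In characteristic $p$, let $Q\ge1$ be the largest power of $p$ such that all three are $Q$-th powers in $K$. In characteristic $0$, let $Q=1$. Write $\alpha_i=g_i^Q$, so that
\begin{equation}\label{eq:normal}
z=g_0^Q+xg_1^Q+yg_2^Q .
\end{equation}
The $g_i$ are regular on $U$, because $U$ is normal. An element of $K$ killed by $\partial_x$ and $\partial_y$ is a $p$-th power, or a constant in characteristic $0$. So some derivative of some $g_i$ is nonzero. By symmetry we may suppose that it is $\varphi=\partial_xg_i$.

We claim that
\begin{equation}\label{eq:H}
\varphi^Q=H/F_z^{2Q+1}\quad\text{for a polynomial $H$ of degree at most $3Qe$.}
\end{equation}
Consider the Taylor homomorphism $K\to K[[s]]$ sending $(x,y,z)$ to $(x+s,y,z+\zeta)$, where $\zeta\in sK[[s]]$ solves $F(x+s,y,z+\zeta)=0$. It sends $g_i$ to $g_i+s\varphi+\cdots$, so $\varphi^Q$ is the coefficient of $s^Q$ in the image of $\alpha_i=G/F_z$. Write $F(x+s,y,z+\zeta)=\sum F_{ab}s^a\zeta^b$, where $\deg F_{ab}\le e-a-b$. Substituting $s=F_z^2\sigma$ and $\zeta=F_z\eta$ gives
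\[
\eta=-F_x\sigma-\sum_{a+b\ge2}F_{ab}F_z^{2a+b-2}\sigma^a\eta^b .
\]
Say that a series has weight $w$ if, for every $h$, its coefficient of $\sigma^h$ is given by a polynomial of degree at most $w+h(2e-3)$. Weights add under multiplication, $\sigma$ has weight $3-2e$, and $F_z$ has weight $e-1$. By induction on $h$, the displayed recursion shows that $\eta$ has weight $2-e$. Hence $s$ and $\zeta$ have weight $1$, and the image of $G$ has weight $e$. Because $s$ and $\zeta$ are multiples of $F_z$, the image of $F_z$ is $F_z$ times a series of weight $0$ with constant term $1$. The image of $G/F_z$ is therefore $F_z^{-1}$ times a series of weight $e$. Taking the coefficient of $\sigma^Q$ gives \eqref{eq:H}.

Let $\Gamma=X\cap V(F_zH)$. On $U$, the function $H$ is a unit times the $Q$-th power of a regular function. So each line of $X\cap V(H)$ that meets $U$ has multiplicity at least $Q$ in this intersection, and by B\'ezout's theorem there are at most $3e^2$ such lines. At most $e(e-1)$ lines lie in $X\cap V(F_z)$. On a line of $X$ not contained in $\Gamma$, the polynomial $F_z$ has fewer than $e$ zeros. The zeros of $H$ on that line which lie in $U$ have multiplicity at least $Q$, so there are at most $3e$ of them. This proves the first assertion.

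Now let $P=(x_0,y_0,z_0)\in X\setminus\Gamma$, so that $\varphi(P)\ne0$. Expand $z$ as a power series in $u=x-x_0$ and $w=y-y_0$. A line of $X$ through $P$ is determined by its direction $(u:w)$, and every homogeneous term of the series of degree at least $2$ vanishes at that direction. If the line is defined over $k$, its direction lies in $\P^1(k)$.

Suppose $Q=1$. Since $d\alpha_0=-x\,d\alpha_1-y\,d\alpha_2$, one of $d\alpha_1,d\alpha_2$ is nonzero at $P$. The quadratic term of $z$ is then nonzero, so there are at most two lines, and we take $r=1$.

Suppose $Q>1$, and let $r$ be the order of the field $k_0=\{t\in k:t^Q=t\}$. Let $\lambda_0,\lambda_1,\lambda_2$ be the linear terms at $P$ of $g_0+x_0^{1/Q}g_1+y_0^{1/Q}g_2$, $g_1$ and $g_2$. They are not all zero, and \eqref{eq:normal} gives
\[
z=(\text{degree}\le1)+\lambda_0^Q+(u\lambda_1^Q+w\lambda_2^Q)+(\text{degree}\ge2Q).
\]
If $\lambda_1=\lambda_2=0$, there is at most one line. Otherwise $\Phi=u\lambda_1^Q+w\lambda_2^Q$ is a nonzero element of the span of $u^{Q+1},u^Qw,uw^Q,w^{Q+1}$. This span is preserved by linear substitutions. If $\Phi$ has three zeros in $\P^1(k)$, move them to $0,1,\infty$ by an element of $GL_2(k)$. Then $\Phi$ becomes a nonzero multiple of $u^Qw-uw^Q$, whose zeros in $\P^1(k)$ are the $r+1$ points of $\P^1(k_0)$. This proves the second assertion.

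Finally, when $Q>1$ the expansion shows that a general tangent line at $P$ meets $X$ there with multiplicity $Q$ or $Q+1$. Hence $r\le Q\le e$. If $r>2$ then $Q>2$, so the quadratic term of $z$ vanishes on a dense open set, and $X$ is flexy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:three} and of the asymptotic formula in Corollary~\ref{co:fq}]
By counting parameters, $S$ lies in the zero set of a nonzero polynomial of degree $d\le(6|S|)^{1/3}$. If $|S|<cN^3$ then $d\le N/100$, and this zero set contains every line of $L$. Let $X_i$ be its components, and $e_i$ their degrees. For each $X_i$ which is not a plane, let $r_i$ and $\Gamma_i$ be given by Lemma~\ref{le:local}.

Discard the lines which lie in a planar component, in two components, or in some $\Gamma_i$. There are at most
\[
2Nd+\sum_{i<i'}e_ie_{i'}+4\sum_ie_i^2\le2Nd+4d^2
\]
of them. Let $L_i$ be the set of remaining lines in $X_i$. Let $S_i$ be the set of points of $S$ which lie on $X_i\setminus\Gamma_i$ and on no other component. The $S_i$ are disjoint, and each line of $L_i$ contains at least $N-4e_i-(d-e_i)\ge N-4d$ points of $S_i$. By the lemma,
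\begin{equation}\label{eq:count}
(r_i+1)|S_i|\ge(N-4d)|L_i|,\qquad\sum_i|L_i|\ge N^2-2Nd-4d^2 .
\end{equation}

The sets $L_i$ with $r_i\le2$ contain at most $3|S|/(N-4d)\le4cN^2$ lines in all. Those with $|L_i|\le2Ne_i$ contain at most $N^2/50$. So at least $N^2/2$ lines belong to components with $r_i>2$ and $|L_i|>2Ne_i$. These components are flexy, which proves the second conclusion. Among them choose $X_i$ with $r=r_i$ as large as possible. Then $k$ has a subfield of order $r$, and \eqref{eq:count} gives $(r+1)|S|\ge(N-4d)N^2/2$. Hence $|S|\ge N^3/(3r)$.

Next put $h=\lfloor N/2\rfloor$. A polynomial of degree at most $h$ which vanishes on $S_i$ vanishes on all the lines of $L_i$. There are more than $he_i$ of these, so by B\'ezout's theorem it vanishes on $X_i$. Consequently
\[
|S_i|\ge\binom{h+3}{3}-\binom{h-e_i+3}{3}\ge\frac{e_i(h-e_i+1)^2}{2}\ge\frac{rN^2}{10},
\]
which completes the proof of the theorem.

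For the corollary, let $r$ now be the order of the largest proper subfield of $\F_q$. We may assume that $r$ is large. Take $N=q$, and let $S$ be a union of minimal size, so that $|S|\le q^3/r$. Then $d\le(6/r)^{1/3}q\le q/100$, and \eqref{eq:count} holds. Each $r_i$ is $1$ or the order of a subfield of $\F_q$, and $r_i\le d<q$, so $r_i\le r$. Summing \eqref{eq:count} gives $(r+1)|S|\ge(1-O(r^{-1/3}))q^3$.
\end{proof}

\bigskip

It remains to prove Theorem~\ref{th:all}. The plan is to attach to a typical incident pair $(x,\ell)$ a variety of bounded degree which depends only on $x$ and also depends only on $\ell$. We find it by comparing osculating spaces at $x$ with osculating spaces along $\ell$. This adapts the way multiplicities are propagated along rational curves in the boundedness theorems for Fano varieties \cite{Na,KMM}, together with a gap argument of the kind used in \cite{EKL}. We use an ultrafilter to give a meaning to ``typical'', and so we obtain no explicit value of $C(n)$.

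\begin{proof}[Proof of Theorem~\ref{th:all}]
Suppose the theorem fails for some $n$. For each positive integer $i$, choose $(k_i,N_i,S_i)$ for which the conclusion fails with $C=i$. We may take $k_i$ algebraically closed. Since $\A^n$ alone is not an admissible covering, $N_i^n>i|S_i|\ge i$. Put $d_i=\lceil N_i/i^{1/(2n)}\rceil$. Then
\[
d_i/N_i\to0,\qquad N_i^{\,j}\le i^{1/2}d_i^{\,j}\quad(0\le j\le n).
\]

A {\em flag} of index $i$ is a pair $(x,\ell)$, where $\ell$ is a line containing at least $N_i$ points of $S_i$ and $x$ is one of those points. Let $\Omega$ be the disjoint union over $i$ of the sets of flags. We regard $x$ and $\ell$ as each determining the index. Call a subset of $\Omega$
\begin{itemize}
\item {\em thin} if there is a $B$ such that, for all large $i$, no line occurs in more than $Bd_i$ of its flags of index $i$;
\item {\em cheap} if there is a $B$ such that, for all large $i$, the lines occurring in its flags of index $i$ can be covered by varieties $Z$ of degree at most $B$ with $\sum d_i^{\dim Z}\le B|S_i|$.
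\end{itemize}
Both classes are closed under subsets and finite unions. If $\Omega$ were the union of a thin set and a cheap set, then for large $i$ every line would occur in the cheap set. This would give a covering with $\sum N_i^{\dim Z}\le Bi^{1/2}|S_i|$, contrary to the choice of $S_i$. Hence there is an ultrafilter $\U$ on $\Omega$ containing no thin set and no cheap set. We write ``a.e.''\ for ``on a set belonging to $\U$''. Any given lower bound on $i$ holds a.e., since the flags of bounded index form a thin set.

Let $\mathbf k$ be the field of functions on $\Omega$ which take values in $k_i$ at flags of index $i$, modulo equality a.e. It has characteristic $0$, because the characteristic of $k_i$ is $0$ or at least $N_i$. Fix a direction vector $v$ for each line. Then $x$ and $v$ define elements of $\mathbf k^n$.

A function on $\Omega$, with values of any kind, is a {\em point function} if on some set in $\U$ its value is determined by $x$. It is a {\em line function} if on some set in $\U$ its value is determined by $\ell$. It is {\em invariant} if it is both. Let $R$ be the ring of line functions $f$ with values in $k_i[Y_1,\dots,Y_n]$ such that, for some constant $B$, we have $\deg f\le Bd_i$ a.e. Let $R_0\subset R$ be the subring of invariant ones. Both rings are closed under the partial derivatives $\partial_a=\partial/\partial Y_a$. Each $f\in R$ has a value $f(x)\in\mathbf k$. Let $E_0\subset E$ be the subfields of $\mathbf k$ generated by the values of $R_0$ and of $R$. The elements of $E_0$ are point functions. The coordinates of $x$ lie in $E_0$, and those of $v$ lie in $E$.

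\begin{lem}\label{le:D}
If $f\in R$ and $f(x)=0$, then $f$ vanishes identically on $\ell$ a.e. The rule $D(f(x))=\sum_av_a\partial_af(x)$ defines a derivation $D$ of $E$, and every element killed by $D$ is a line function.
\end{lem}

\begin{proof}
Restrict to a set in $\U$ on which $f$ is determined by $\ell$ and has degree at most $Bd_i$. The flags in this set at which $f$ vanishes at $x$, but not on all of $\ell$, form a thin set. This proves the first statement, and it shows that $D$ is well defined. Suppose $D(f(x)/g(x))=0$. Apply the first statement to $\sum_av_a(g\,\partial_af-f\,\partial_ag)$. We find that, a.e., the restriction of $f/g$ to $\ell$ has derivative zero. Its degree is $O(d_i)$, which is less than $N_i$ a.e., and hence less than the characteristic if that is positive. So the restriction is constant, and its value is determined by $\ell$.
\end{proof}

Let $\g$ be the set of derivations $\delta$ of $E$ which obey the chain rule on $R_0$:
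\[
\delta(f(x))=\sum_a\delta(x_a)\,\partial_af(x)\qquad\text{for all }f\in R_0 .
\]
It contains $D$. It is closed under commutators, because the second derivatives of $f$ cancel. Define a ``tangent space''
\[
T=\Bigl\{w\in E_0^n:\ \sum_aw_a\partial_af(x)=0\text{ for all }f\in R_0\text{ with }f(x)=0\Bigr\},
\]
and let $j=\dim_{E_0} T$. Permute the coordinates so that $T$ projects isomorphically onto the first $j$ of them. For each $w\in T$, the rule $f(x)\mapsto\sum_a w_a\partial_af(x)$ defines a derivation of $E_0$. Since the characteristic is $0$, it extends to a derivation of $E$. We thus obtain $\delta_1,\dots,\delta_j\in\g$ which preserve $E_0$, and such that, for $a,b\le j$, $\delta_a(x_b)$ is $1$ if $a=b$ and $0$ otherwise. For any $\delta\in\g$, the vector $\delta(x)$ satisfies the linear equations defining $T$. Therefore
\begin{equation}\label{eq:span}
\delta=\sum_{a\le j}\delta(x_a)\,\delta_a\quad\text{on }E_0 .
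\end{equation}
Applied to their commutators, this shows that the $\delta_a$ commute on $E_0$.

\begin{lem}\label{le:Z}
There is an invariant function $Z$ on $\Omega$ whose value is a.e.\ a variety containing $\ell$, of dimension at most $j$, and of degree bounded in terms of $n$.
\end{lem}

\begin{proof}
Choose $m=m(n)$ so large that $\binom{m+h+1}{h+1}>\binom{nm+h}{h}$ for $0\le h\le n$. Let $\nu(y)$ be the vector of all monomials of degree at most $m$ in $y_1,\dots,y_n$, and let derivations act on vectors coordinatewise. For $t\ge0$ define $E$-vector spaces
\begin{align*}
O_t&=\operatorname{span}\{\delta_1^{\beta_1}\cdots\delta_j^{\beta_j}\nu(x):\ \beta_1+\dots+\beta_j\le t\},\\
P_t&=\operatorname{span}\{\xi_1\cdots\xi_sD^u\nu(x):\ 0\le s\le t,\ u\ge0,\ \xi_1,\dots,\xi_s\in\g\}.
\end{align*}
The space $O_t$ has dimension at most $\binom{t+j}{j}$. It is spanned by vectors with entries in $E_0$, and these are point functions. By \eqref{eq:span}, every element of $\g$ maps $O_t$ into $O_{t+1}$. Since $D(x)=v$ and $D(v)=0$, we have $D^{m+1}\nu(x)=0$. Hence
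\begin{equation}\label{eq:sandwich}
O_t\subset P_t\subset O_{t+m}.
\end{equation}
Moreover $P_t$ is stable under $D$, because
\[
D\xi_1\cdots\xi_s=\xi_1\cdots\xi_sD+\sum_{h}\xi_1\cdots[D,\xi_h]\cdots\xi_s .
\]
If $b$ belongs to the reduced echelon basis of $P_t$, then $Db$ lies in $P_t$ and vanishes at every pivot position, so $Db=0$. By Lemma~\ref{le:D}, the entries of $b$ are line functions.

Choose representatives for the entries of these bases, for $t\le(n+1)m$. At each flag we obtain vector spaces over $k_i$, again written $O_t$ and $P_t$. The $O_t$ are point functions and the $P_t$ are line functions. The dimension bounds, the inclusions \eqref{eq:sandwich} and the relation $\nu(x)\in O_0$ hold a.e., since they amount to finitely many linear identities in $\mathbf k$. From now on we work at such a flag.

For a subspace $W$, put $V(W)=\{y\in\A^n:\nu(y)\in W\}$. This set is defined by equations of degree at most $m$, so by B\'ezout's inequality the degrees of its components sum to at most $m^n$. We have
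\[
x\in V(O_0)\subset V(P_0)\subset V(O_m)\subset V(P_m)\subset\dots\subset V(O_{(n+1)m}).
\]
For some $s\le n$, the sets $V(O_{sm})$ and $V(O_{(s+1)m})$ have the same local dimension at $x$. Let $Z$ be a component of $V(O_{sm})$ through $x$ of that dimension. Then $Z$ is also a component of the intermediate set $V(P_{sm})$.

Thus $Z$ belongs to a list of at most $(n+1)m^n$ varieties determined by $x$, and also to such a list determined by $\ell$. Order each list. The position of $Z$ in either list takes finitely many values, so it is constant a.e. Therefore $Z$ is invariant.

The degree of $Z$ is at most $m^n$, so a line not contained in $Z$ meets it in at most $m^n$ points. As $Z$ is a line function and $x\in Z$, it follows that $\ell\subset Z$ a.e. Finally, some $\dim Z$ of the coordinates are algebraically independent on $Z$. So the vectors $\nu(y)$ with $y\in Z$ span a space of dimension at least $\binom{m+\dim Z}{\dim Z}$. They lie in $O_{nm}$, which has dimension at most $\binom{nm+j}{j}$. The choice of $m$ now gives $\dim Z\le j$.
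\end{proof}

Fix a set $\Omega'\in\U$ on which $Z$ is determined by $x$, is determined by $\ell$, and has the properties stated in Lemma~\ref{le:Z}. For each value $Z$, let $S_Z\subset S_i$ be the set of points of the flags in $\Omega'$ having that value. These sets are pairwise disjoint. So the flags of $\Omega'$ with $|S_Z|\ge\binom{d_i+j}{j}$ form a cheap set: for each index $i$, the varieties arising from them satisfy
\[
\sum d_i^{\dim Z}\le\sum d_i^{\,j}\le j!\sum|S_Z|\le j!\,|S_i| .
\]
Hence $|S_Z|<\binom{d_i+j}{j}$ a.e. For each such $Z$, choose a nonzero polynomial $f\in k_i[Y_1,\dots,Y_j]$ of degree at most $d_i$ vanishing on $S_Z$. Since $f$ depends only on $Z$, we have $f\in R_0$, and $f(x)=0$.

Order the multi-indices by total degree, and then lexicographically. At each flag let $\alpha$ be the first multi-index with $\partial^\alpha f(x)\ne0$. It exists a.e., because $d_i$ is less than the characteristic if that is positive, and it is a point function. Let $\alpha'$ be the first multi-index such that $\partial^{\alpha'}f$ does not vanish identically on $\ell$. This is a line function, and Lemma~\ref{le:D} applied to $\partial^{\alpha'}f$ shows that $\alpha=\alpha'$ a.e. Thus $\alpha$ is invariant.

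Since $f(x)=0$, there is an $a\le j$ with $\alpha_a>0$ a.e. Let $\beta$ be obtained from $\alpha$ by subtracting $1$ from that entry, and put $g=\partial^\beta f$. Then $g\in R_0$, and $g(x)=0$ by the minimality of $\alpha$. As $g$ involves only $Y_1,\dots,Y_j$, the chain rule gives
\[
0=\delta_a(g(x))=\partial_ag(x)=\partial^\alpha f(x)\neq0 .
\]
This contradiction proves the theorem.
\end{proof}

\end{document}
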